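\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cc}{\mathsf c}
\newcommand{\ee}{\mathsf e}

\begin{document}

\title[Lefschetz properties for the canonical parameters]{Lefschetz properties of barycentric subdivisions\\ for the canonical system of parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kubitzke and Nevo proved that the barycentric subdivision of a shellable simplicial complex is almost strong Lefschetz for a generic linear system of parameters. We prove this property, and its surjective counterpart, for the canonical (colored) system of parameters and for every Cohen--Macaulay regular CW complex in characteristic zero. If every top cell lies in a cycle, we obtain the full strong Lefschetz property. This proves the colored Lefschetz conjecture of Cook, Juhnke-Kubitzke, Murai and Nevo for barycentric subdivisions of spheres of every dimension. We also prove Karu's 2005 conjecture on Lefschetz operations for the $cd$-index. Finally, we show that our range of degrees is optimal, which disproves the weak Lefschetz conjecture of Kubitzke and Nevo.
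\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite regular CW complex of dimension $d-1\ge0$, for example a simplicial or polyhedral complex. Its barycentric subdivision $\sd\Gamma$ is the simplicial complex of chains of nonempty cells. Suppose that $\Gamma$ is Cohen--Macaulay (CM) over an infinite field $k$, that is, the face ring $k[\sd\Gamma]$ is CM. Put $\rk\sigma=\dim\sigma+1$. The face ring has a \emph{canonical}, or \emph{colored}, linear system of parameters (l.s.o.p.) \cite{BG}:
\begin{equation}\label{eq:theta}
\theta_i=\sum_{\rk\sigma=i}x_\sigma\qquad(1\le i\le d).
\end{equation}
We write $A(\Gamma)=k[\sd\Gamma]/(\theta_1,\dots,\theta_d)$. For this or any other Artinian reduction $A$, and a linear form $\omega$, consider the maps
\begin{equation}\label{eq:maps}
\omega^{j-i}\colon A_i\longrightarrow A_j\qquad(0\le i\le j\le d).
\end{equation}

\subsection*{Previous results}
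Kubitzke and Nevo \cite[Theorem 1.1]{KN} proved that, for a shellable simplicial complex, a \emph{generic} l.s.o.p.\ and a generic $\omega$, the maps \eqref{eq:maps} are injective when $i+j<d$. They conjectured that the barycentric subdivision of every CM simplicial complex has the weak Lefschetz property.

Murai and Yanagawa \cite[Theorem 6.2]{MY} extended the theorem to CM polyhedral complexes over $\mathbb R$ and added surjectivity for $i+j>d$. This gives the weak Lefschetz property for even $d$. The generic Lefschetz theorem for spheres \cite{Ad,PP,APP,KX} allows arbitrary cells in characteristic zero, and the statement is recorded in that generality in \cite[\S4]{JM}. Adiprasito and Yashfe \cite[Theorem 46]{AY} proved injectivity for more general subdivisions. For doubly CM complexes, injectivity extends to $i+j=d$ \cite{APP}.

All of these results use a generic l.s.o.p. They do not give the corresponding statements for \eqref{eq:theta}, whereas a Lefschetz theorem for \eqref{eq:theta} implies the generic one by semicontinuity. Cook, Juhnke-Kubitzke, Murai and Nevo \cite[Conjecture 1.3]{CJMN} conjectured that in characteristic zero every balanced sphere is strong Lefschetz for the colored l.s.o.p., and they proved this for $2$-spheres. The analogous statement for coarser colorings is false \cite{CJMN,Oba}. Oba's multigraded Lefschetz theorem \cite[Theorem 1.1]{Oba}, applied to \eqref{eq:theta}, concerns only the map $A_0\to A_d$. Earlier, Karu \cite[Conjecture 1.3]{Ka} had conjectured a finer, multigraded statement for barycentric subdivisions of complete fans. To my knowledge his conjecture has remained open, as has the conjecture of \cite{CJMN} even for barycentric subdivisions of polytope boundaries.

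\subsection*{New results}
Call a cell \emph{polytopal} if its face poset is that of a convex polytope. ``General'' means ``in a nonempty Zariski open set''.

\begin{main}\label{A}
Let $\Gamma$ be a $(d-1)$-dimensional regular CW complex that is CM over an infinite field $k$. Assume that $\operatorname{char}k=0$, or that $\operatorname{char}k\ge d$ and all cells are polytopal. Let $A=A(\Gamma)$ be the reduction by the canonical l.s.o.p., and let $\omega$ be a general linear form.
\begin{enumerate}
\item The map \eqref{eq:maps} is injective if $i+j<d$ and surjective if $i+j>d$.
\item If $\operatorname{char}k=0$ and every $(d-1)$-cell lies in the support of a rational (reduced) $(d-1)$-cycle, then it is also injective for $i+j=d$. Thus all the maps \eqref{eq:maps} have maximal rank.
\item If $\Gamma$ is a sphere and $\operatorname{char}k=0$, or $\Gamma$ is the boundary of a polytope and $\operatorname{char}k>d$, then $\omega^{d-2i}\colon A_i\to A_{d-i}$ is bijective for all $i\le d/2$.
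\end{enumerate}
\end{main}

Part (3) proves the conjecture of \cite{CJMN} for barycentric subdivisions of all regular CW spheres. The hypothesis of (2) is weaker than being doubly CM: it holds for two tetrahedron boundaries glued along an edge.

The bound on the characteristic in (1) is necessary. Indeed $x_\sigma^2=\theta_{\rk\sigma}x_\sigma$ vanishes in $A(\Gamma)$, so $\omega^p=0$ in characteristic $p$, and $\omega^{d-1}=0$ if $0<p<d$. In those characteristics a Lefschetz theorem needs other parameters, as in \cite{KN}.

Theorem \ref{A} follows from a multigraded structure theorem, which has no such bound. Write $\omega=\omega_1+\dots+\omega_d$, where $\omega_i$ involves only cells of rank $i$. Give $x_\sigma$ the multidegree $\varepsilon_{\rk\sigma}$, where the $\varepsilon_i$ are the unit vectors. For $I\subseteq J\subseteq[d]$, define the \emph{interval module}
\[
k[I,J]=k[\omega_1,\dots,\omega_d]\big/\big(\omega_j^2\ (j\in J\setminus I),\ \ \omega_j\ (j\notin J\setminus I)\big),
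\]
with generator in multidegree $\sum_{i\in I}\varepsilon_i$. Its \emph{weight} is $|I|+|J|$. Its Hilbert function is symmetric about half its weight.

\begin{main}\label{B}
Let $\Gamma$ be a $(d-1)$-dimensional regular CW complex that is CM over an infinite field $k$. Assume that $\operatorname{char}k\in\{0,2\}$, or that all cells are polytopal. For general $\omega$, the ring $A(\Gamma)$ has a filtration by multigraded $k[\omega_1,\dots,\omega_d]$-submodules whose quotients are interval modules of weights $d-1$, $d$ or $d+1$.
\end{main}

The proof also establishes Karu's conjecture (Corollary \ref{cor:karu}). The last theorem shows that the degrees omitted in Theorem \ref{A}(1) cannot be added, even with generic parameters.

\begin{main}\label{C}
For every $d\ge3$ there is a shellable $(d-1)$-dimensional simplicial complex $\Delta$ with the following property. For every field $k$, every l.s.o.p.\ of $k[\sd\Delta]$, every $\omega$ and every $1\le i<d/2$, the map $\omega^{d-2i}\colon A_i\to A_{d-i}$ is neither injective nor surjective.
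\end{main}

Taking $i=(d-1)/2$ disproves the Kubitzke--Nevo conjecture for every odd $d\ge3$ and answers \cite[Question 4.5]{JM}.

\subsection*{Method}
Sections \ref{sec:con} and \ref{sec:fil} recast Karu's ``main construction'' \cite{Ka} so that it applies to CM complexes, without Poincar\'e duality. Its numerical counterpart is the extended $cd$-index of \cite{MY}. The forms in Section \ref{sec:forms} are versions of Karu's pairings. The main new step is to show that these forms are anisotropic. The idea of proving anisotropy in characteristic two is due to Papadakis and Petrotou \cite{PP}, and we lift to characteristic zero as in \cite{APP,KX}. We do not use the $g$-theorem or any earlier anisotropy theorem for face rings.

\section{The construction}\label{sec:con}

A \emph{complex} is a finite regular CW complex, together with an empty cell of rank $0$. Its rank is the largest rank of a cell. Let $\Gamma^{(i)}$ be the subcomplex of cells of rank at most $i$. The boundary $\partial\sigma$ of a nonempty cell is a sphere of rank $\rk\sigma-1$. The sphere of rank $0$ is $\{\emptyset\}$.

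Fix a commutative ring $\K$ and a scalar $a_\sigma\in\K$ for each nonempty cell. Put $R(\Gamma)=\K[\sd\Gamma]$, multigraded as above. We call the coordinates of a multidegree \emph{colors}. We regard $\theta_j$ and $\omega_j$ as independent variables, which act on $R(\Gamma)$ as $\sum_{\rk\sigma=j}x_\sigma$ and $\sum_{\rk\sigma=j}a_\sigma x_\sigma$. If $M$ is graded by the colors greater than $i$, let $M[s]$ be its part of degree $s$ in color $i+1$. We view $M[s]$ as graded by the colors greater than $i+1$.

A \emph{word} is a string in the letters $\cc,\ee$ in which each $\ee$ is immediately preceded by $\cc$. (The pair $\cc\ee$ corresponds to the letter $d$ of the $cd$-index.) For a word $w$ of length $|w|=i$ we define a degree-preserving map
\[
\varphi_w\colon X_w(\Gamma)\longrightarrow Y_w(\Gamma)
\]
of $\K[\theta_j,\omega_j:j>i]$-modules, graded by the colors greater than $i$. For the empty word it is the identity of $R(\Gamma)$. Recursively,
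\begin{align*}
&X_{w\cc}=X_w[0],\qquad Y_{w\cc}=Y_w[1]/\theta_{i+1}Y_w[0],&&\varphi_{w\cc}=\omega_{i+1}\varphi_w,\\
&X_{w\ee}=Y_{w\ee}=Y_w[0]/\varphi_wX_w[0],&&\varphi_{w\ee}=\mathrm{id}.
\end{align*}
Only graded pieces and cokernels occur, so the construction commutes with any change of the base ring. It is also functorial: a subcomplex $\Lambda\subseteq\Gamma$ gives restriction maps $x\mapsto x|_\Lambda$ on $X_w$ and $Y_w$, and these commute with $\varphi_w$.

\begin{lemma}\label{lem:local}
Let $|w|=i$, and let $b$ be a multidegree in the colors greater than $i$. For a chain $\gamma$ of cells whose set of ranks is the support of $b$, put $\Gamma_\gamma=(\partial\min\gamma)^{(i)}$. For the empty chain put $\Gamma_\gamma=\Gamma^{(i)}$. Then
\[
X_w(\Gamma)_b=\bigoplus_\gamma X_w(\Gamma_\gamma),
\]
and likewise for $Y_w$ and $\varphi_w$.

For $j>i$ and $x$ of degree $b$, the component of $\theta_jx$ at a chain $\gamma'$ is the restriction to $\Gamma_{\gamma'}$ of the component of $x$ at the corresponding subchain $\gamma\subseteq\gamma'$. The component of $\omega_jx$ is $a_\sigma$ times this, where $\sigma\in\gamma'$ has rank $j$. In particular, $\theta_j$ maps degree $b$ bijectively to degree $b+\varepsilon_j$ whenever $b_j\ge1$.
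\end{lemma}

\begin{proof}
Group the monomials of $R(\Gamma)$ by their factors of rank greater than $i$. The part of degree $b$ in those colors is then $\bigoplus_\gamma R(\Gamma_\gamma)$, as a module over $\K[\theta_l,\omega_l:l\le i]$. The operators $\theta_j,\omega_j$ act on these parts as described. The first $i$ steps of the construction are additive functors, applied separately for each $b$.
\end{proof}

From now until Section \ref{sec:proofs}, $\K$ is a field or a discrete valuation ring. ``Free'' means having a finite homogeneous basis. A complex $\Gamma$ of rank $n$ is \emph{CM} if $R(\Gamma)$ is free over $\K[\theta_1,\dots,\theta_n]$. Over a field this is the usual notion. Over a discrete valuation ring it follows from being CM over the residue field: lift a basis, apply Nakayama's lemma in each degree, and compare ranks. So spheres are always CM. Skeleta of CM complexes are CM, because $R(\Gamma^{(i)})$ is the part of $R(\Gamma)$ of degree zero in all colors greater than $i$.

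\begin{definition}
A sphere $\Sigma$ of rank $n$ is \emph{good} if $\varphi_v(\Sigma)$ is bijective for all words $v$ of length $n$. A complex is \emph{admissible} if it is CM and the boundary of each nonempty cell is good.
\end{definition}

\begin{lemma}\label{lem:free}
Let $\Gamma$ be admissible of rank $n$, and let $|w|=i\le n$. Then $X_w$ and $Y_w$ are free over $T_i=\K[\theta_{i+1},\dots,\theta_n]$. If $i<n$, then $\varphi_w$ is injective, and $\varphi_w\colon X_w[s]\to Y_w[s]$ is bijective for $s\ge1$.
\end{lemma}

\begin{proof}
Freeness holds for $i=0$. Assume it for $w$, where $i<n$. If $b_{i+1}\ge1$, Lemma \ref{lem:local} writes $\varphi_w$ in degree $b$ as a direct sum of maps $\varphi_w(\partial\tau)$ with $\rk\tau=i+1$. These are bijective. If $\varphi_wx=0$, it follows that $\theta_{i+1}x=0$, and so $x=0$ by freeness.

The modules $X_{w\cc}$ and $Y_{w\cc}$ are free over $T_{i+1}$. Their bases are the basis elements of $X_w$ of degree $0$, and of $Y_w$ of degree $1$, in color $i+1$.

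Finally, $X_{w\ee}=\coker\varphi_w$ is killed by $\theta_{i+1}$ and has projective dimension at most $1$ over $T_i$. By the Auslander--Buchsbaum formula, its depth is at least $\dim T_i-1=\dim T_{i+1}$. By the same formula over the regular ring $T_{i+1}$, it is free.
\end{proof}

We need a concrete description of the last step. Let $\Gamma$ be admissible of rank $n\ge1$, and let $|w|=n-1$. For a cell $\tau$ of rank $n$, put $V_w(\tau)=X_w(\partial\tau)$. Define
\begin{align*}
W_w(\Gamma)&=X_w[1]=\textstyle\bigoplus_{\rk\tau=n}V_w(\tau),\\
U_w(\Gamma)&=\theta_nX_w[0]=\{(x|_{\partial\tau})_\tau: x\in X_w(\Gamma^{(n-1)})\},\\
U'_w(\Gamma)&=\varphi_w^{-1}\theta_nY_w[0]=\{(\varphi_w^{-1}(y|_{\partial\tau}))_\tau: y\in Y_w(\Gamma^{(n-1)})\}.
\end{align*}
Then $U_w\subseteq U'_w\subseteq W_w$. For $f\in W_w$ write $af=(a_\tau f_\tau)_\tau$. Since $\theta_n$ is injective on $X_w$ and $Y_w$, we have identifications
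\begin{equation}\label{eq:top}
\begin{gathered}
X_{w\cc}=U_w,\qquad Y_{w\cc}=W_w/U'_w,\qquad \varphi_{w\cc}(u)=au+U'_w,\\
X_{w\ee}=Y_{w\ee}=U'_w/U_w.
\end{gathered}
\end{equation}
Under these identifications, restriction to an admissible subcomplex of rank $n$ forgets the components outside that subcomplex.

\section{The filtration}\label{sec:fil}

In this section $\K=k$ is a field.

\begin{proposition}\label{prop:fil}
Let $\Gamma$ be admissible of rank $n\ge1$. Then $A(\Gamma)$ has a multigraded filtration whose quotients are interval modules of weights $n-1$, $n$ or $n+1$. In this filtration, weight $n-1$ occurs exactly when some $\varphi_v(\Gamma)$ with $|v|=n$ is not injective. Weight $n+1$ occurs exactly when some such map is not surjective.
\end{proposition}

\begin{proof}
A bar denotes reduction modulo all remaining variables $\theta_j$. For a word $w$ of length $i\le n$ ending in $\cc$, put $N_w=\overline X_w\oplus\overline Y_w$. Give the summands degrees $0$ and $1$ in color $i$. Let $\omega_i$ act by $\overline\varphi_w$ on the first summand and by zero on the second. This makes $N_w$ a graded module over $k[\omega_i,\dots,\omega_n]$. The definitions and the last sentence of Lemma \ref{lem:local} give
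\[
A(\Gamma)=N_\cc,\qquad \overline X_{w\ee}=N_{w\ee\cc}\quad\text{if }i+2\le n.
\]
We prove the assertion for $N_w$ by descending induction on $i$. In this version the central weight $n$ is replaced by the number of colors, $n-i+1$, and $v$ ranges over the words of length $n$ that begin with $w$.

If $i=n$, then $\varphi_w$ is a map of vector spaces. Its kernel, image and cokernel decompose $N_w$ into interval modules of weights $0$, $1$ and $2$, respectively.

Let $i<n$, and abbreviate $X=X_w$, $Y=Y_w$, $\theta=\theta_{i+1}$ and $Q=X_{w\ee}$. Lemma \ref{lem:free} gives exact sequences
\begin{equation}\label{eq:two}
\begin{gathered}
0\to X[0]\xrightarrow{\varphi_w}Y[0]\to Q\to0,\\
0\to Q\xrightarrow{\varphi_w^{-1}\theta}X[1]/\theta X[0]\xrightarrow{\varphi_w}Y[1]/\theta Y[0]\to0.
\end{gathered}
\end{equation}
The maps commute with $\theta_j$ and $\omega_j$ for $j>i+1$. All terms are free over $T_{i+1}$, so the sequences stay exact after reduction.

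Let $N^{st}$ be the part of $N_w$ of degree $(s,t)$ in the colors $(i,i+1)$. By \eqref{eq:two}, the map $\omega_i\colon N^{00}\to N^{10}$ is injective with cokernel $\overline Q$. The map $\omega_i\colon N^{01}\to N^{11}$ is surjective with kernel $N'\cong\overline Q$. Consider the submodules
\[
N'\ \subseteq\ N''=N^{00}\oplus\omega_iN^{00}\oplus N^{01}\oplus N^{11}\ \subseteq\ N_w.
\]
The modules $N'$ and $N_w/N''$ are copies of $\overline Q$, placed in degrees $(0,1)$ and $(1,0)$. On $N''/N'$, the operator $\omega_i$ is a bijection from degree $0$ to degree $1$ in color $i$. The latter part is $\omega_iN^{00}\oplus N^{11}\cong N_{w\cc}$. Hence
\[
N''/N'\cong k[\omega_i]/(\omega_i^2)\otimes_kN_{w\cc}.
\]

The induction hypothesis applies to $N_{w\cc}$, and to $\overline Q=N_{w\ee\cc}$ if $i+2\le n$. If $i+1=n$, then $\overline Q$ is a sum of interval modules of weight $0$ on no colors, and $\varphi_{w\ee}$ is bijective. Tensoring with $k[\omega_i]/(\omega_i^2)$ adds one color and adds $1$ to each weight. Placing a module in degree $(0,1)$ or $(1,0)$ adds two colors and adds $2$ to each weight. This completes the induction.
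\end{proof}

\begin{corollary}\label{cor:inj}
An admissible sphere $\Sigma$ of rank $n$ is good if all $\varphi_v(\Sigma)$ with $|v|=n$ are injective.
\end{corollary}

\begin{proof}
We may assume $n\ge1$. All weights in the filtration are at least $n$. By the Dehn--Sommerville relations, the average degree of a homogeneous basis of $A(\Sigma)$ is $n/2$. So weight $n+1$ does not occur.
\end{proof}

\section{Bilinear forms}\label{sec:forms}

Again let $\K$ be a field or a discrete valuation ring. Fix incidence numbers $[\sigma:\tau]$ for the augmented cellular chain complex. They equal $\pm1$ when $\tau$ is a facet of $\sigma$, and $0$ otherwise.

Let $\Gamma$ be admissible of rank $n\ge1$. Let $\mu=(\mu_\tau)_{\rk\tau=n}$ be a cycle with coefficients in $\K$, so that $\sum_\tau\mu_\tau[\tau:\rho]=0$ for each $\rho$ of rank $n-1$. By induction on $n$, we define a symmetric bilinear form $B_v$ on $X_v(\Gamma)$ for each word $v$ of length $n$. When $\Gamma=\partial\sigma$ and $\mu_\tau=[\sigma:\tau]$, this is a form on $V_v(\sigma)$, which we denote by $B_v^\sigma$. To start the induction, for a vertex $\sigma$ let $B^\sigma_\emptyset$ be multiplication on $V_\emptyset(\sigma)=\K$.

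For $|w|=n-1$ and $f,g\in W_w(\Gamma)$, put
\[
\langle f,g\rangle_\Gamma=\sum_{\rk\tau=n}\mu_\tau B_w^\tau(f_\tau,g_\tau).
\]
Using \eqref{eq:top}, define
\begin{align*}
B_{w\cc}(f,g)&=\langle f,ag\rangle_\Gamma&&(f,g\in U_w),\\
B_{w\ee}(f+U_w,\,g+U_w)&=\langle f,g\rangle_\Gamma&&(f,g\in U'_w).
\end{align*}
The second form is well defined by the next lemma, which is part of the same induction. All these forms commute with change of the base ring.

\begin{lemma}\label{lem:orth}
$\langle U_w(\Gamma),U'_w(\Gamma)\rangle_\Gamma=0$.
\end{lemma}

\begin{proof}
If $n=1$, both spaces consist of the constant tuples, and $\sum_\tau\mu_\tau=0$.

Let $n\ge2$. Let $w'$ be $w$ without its last letter, and put $\Lambda=\Gamma^{(n-1)}$. For all $f,g\in W_{w'}(\Lambda)$, the cycle condition gives
\begin{equation}\label{eq:cycle}
\sum_\tau\mu_\tau\langle f|_{\partial\tau},g|_{\partial\tau}\rangle_{\partial\tau}
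=\sum_{\rk\rho=n-1}\Big(\sum_\tau\mu_\tau[\tau:\rho]\Big)B^\rho_{w'}(f_\rho,g_\rho)=0.
\end{equation}

Suppose $w=w'\ee$. An element of $U_w(\Gamma)=U'_w(\Gamma)$ is the tuple of classes of the $f|_{\partial\tau}$, for some $f\in U'_{w'}(\Lambda)$. The pairing of two such elements is the left side of \eqref{eq:cycle}.

Suppose $w=w'\cc$. An element of $U_w(\Gamma)$ is $(f|_{\partial\tau})_\tau$ with $f\in U_{w'}(\Lambda)$. An element of $U'_w(\Gamma)$ is a tuple of elements $z_\tau\in U_{w'}(\partial\tau)$ such that, for a single $g\in W_{w'}(\Lambda)$,
\[
az_\tau\equiv g|_{\partial\tau}\pmod{U'_{w'}(\partial\tau)}\qquad\text{for all }\tau.
\]
The lemma for $\partial\tau$ gives
\[
B_w^\tau(f|_{\partial\tau},z_\tau)=\langle f|_{\partial\tau},az_\tau\rangle_{\partial\tau}=\langle f|_{\partial\tau},g|_{\partial\tau}\rangle_{\partial\tau}.
\]
Now \eqref{eq:cycle} applies again.
\end{proof}

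By Lemma \ref{lem:orth} and \eqref{eq:top},
\begin{equation}\label{eq:iso}
\varphi_{w\cc}(u)=0\quad\Longrightarrow\quad B_{w\cc}(u,u)=\sum_\tau a_\tau\mu_\tau B_w^\tau(u_\tau,u_\tau)=0.
\end{equation}

\section{Anisotropy}\label{sec:an}

In this section and the next, the $a_\sigma$ are independent indeterminates. We write $k(a)$ for the field they generate over $k$. A form $B$ is \emph{anisotropic} if $B(x,x)\ne0$ for all $x\ne0$. We use the following standard case of Springer's theorem.

\begin{lemma}\label{lem:spr}
If $B_1,\dots,B_m$ are anisotropic forms over a field $F$, then the orthogonal sum $t_1B_1\perp\dots\perp t_mB_m$ is anisotropic over $F(t_1,\dots,t_m)$.
\end{lemma}

\begin{proof}
Take a nonzero vector $(x_1,\dots,x_m)$, clear denominators, and fix a monomial order. If $x_j\ne0$ has leading monomial $t^{\alpha_j}$, then $t_jB_j(x_j,x_j)$ has leading monomial $t_jt^{2\alpha_j}$. For different $j$, these exponent vectors differ modulo $2$. So the largest of these monomials cannot cancel.
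\end{proof}

\begin{proposition}\label{prop:an}
Over $\F_2(a)$ and over $\Q(a)$, every sphere $\Sigma$ is good. Moreover, the forms $B_v$ defined by its fundamental cycle are anisotropic.
\end{proposition}

\begin{proof}
\emph{Characteristic two.} We use induction on $n=\rk\Sigma$. The case $n=0$ is trivial. For $n\ge1$, the sphere $\Sigma$ is admissible by induction. For every cell $\sigma$, the spaces and forms attached to $\partial\sigma$ are defined over the field generated by the $a_\rho$ with $\rk\rho<\rk\sigma$. They are anisotropic over that field, again by induction. All the signs $\mu_\tau$ and $[\tau:\rho]$ equal $1$.

Let $v=w\cc$. Then $B_v$ is a restriction of the orthogonal sum of the forms $a_\tau B_w^\tau$. It is anisotropic by Lemma \ref{lem:spr}. By \eqref{eq:iso}, $\varphi_v$ is injective.

Let $v=w\ee$, so that $w=w'\cc$ and $\varphi_v$ is the identity. Take $f\in U'_w(\Sigma)$ with $\langle f,f\rangle_\Sigma=0$. We must show that $f\in U_w(\Sigma)$. Each $f_\tau\in V_w(\tau)=U_{w'}(\partial\tau)$ has components $f_{\tau\rho}\in V_{w'}(\rho)$, indexed by the facets $\rho$ of $\tau$. Each cell $\rho$ of rank $n-1$ lies in exactly two cells $\tau,\tau'$ of rank $n$. Put $\delta_\rho=f_{\tau\rho}+f_{\tau'\rho}$. For a symmetric form $B$ in characteristic two, the function $x\mapsto B(x,x)$ is additive. Therefore
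\[
0=\langle f,f\rangle_\Sigma=\sum_{\rho<\tau}a_\rho B^\rho_{w'}(f_{\tau\rho},f_{\tau\rho})=\sum_\rho a_\rho B^\rho_{w'}(\delta_\rho,\delta_\rho).
\]
By Lemma \ref{lem:spr}, every $\delta_\rho$ is zero. So $g_\rho:=f_{\tau\rho}$ does not depend on $\tau$.

By Lemma \ref{lem:free}, $M=X_{w'}(\Sigma)$ is a free bigraded module over $\K[\theta_{n-1},\theta_n]$. By Lemma \ref{lem:local},
\[
M_{(0,1)}=W_w(\Sigma),\qquad M_{(1,0)}=\bigoplus_\rho V_{w'}(\rho),\qquad M_{(1,1)}=\bigoplus_{\rho<\tau}V_{w'}(\rho),
\]
and the equalities $f_{\tau\rho}=g_\rho$ say that $\theta_{n-1}f=\theta_ng$. Freeness gives $f\in\theta_nM_{(0,0)}=U_w(\Sigma)$, as required.

Thus all $B_v$ are anisotropic and all $\varphi_v$ are injective. By Corollary \ref{cor:inj}, $\Sigma$ is good.

\emph{Characteristic zero.} Let $\mathcal O$ be the localization of $\mathbb Z[a]$ at the prime ideal $(2)$. It is a discrete valuation ring with residue field $\F_2(a)$ and fraction field $\Q(a)$. We show by induction on the rank that every sphere $\Sigma$ is good over $\mathcal O$. By induction $\Sigma$ is admissible over $\mathcal O$. So for $|v|=\rk\Sigma$, the modules $X_v(\Sigma)$ and $Y_v(\Sigma)$ are free over $\mathcal O$ of finite rank. The map $\varphi_v$ is bijective modulo $2$, hence bijective. Thus $\Sigma$ is good over $\mathcal O$, and therefore over $\Q(a)$.

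The forms $B_v$ are now defined over $\mathcal O$. A nonzero isotropic vector over $\Q(a)$ could be scaled to a vector over $\mathcal O$ that is nonzero modulo $2$. This would contradict anisotropy over $\F_2(a)$.
\end{proof}

\begin{corollary}\label{cor:cycle}
Let $\Gamma$ be CM over $\Q$ of rank $n\ge1$. Suppose that every cell of rank $n$ lies in the support of a rational cycle. Then, over $\Q(a)$, all $\varphi_v(\Gamma)$ with $|v|=n$ are injective.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:an}, $\Gamma$ is admissible. A general rational combination of the given cycles is a cycle $\mu$ with all $\mu_\tau\ne0$. The forms $\mu_\tau B_w^\tau$ are anisotropic over $\Q(a_\rho:\rk\rho<n)$. For $v=w\cc$, apply Lemma \ref{lem:spr} and \eqref{eq:iso}. For $v=w\ee$, the map is the identity.
\end{proof}

\section{Polytopes in every characteristic}\label{sec:poly}

This section is needed only in odd characteristic. It replaces anisotropy by line shellings, in the spirit of Stanley's work on the $cd$-index \cite{St}. We allow the void complex, which has no cells at all, and we set all its modules equal to zero.

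Let $\Sigma$ be the boundary complex of an $n$-dimensional polytope $P$, so that $\rk\Sigma=n$. Take a point outside $P$ that lies on no facet hyperplane. The facets visible from it generate one subcomplex, and the other facets generate another. We call this pair, in either order, a \emph{splitting} $(\Sigma^-,\Sigma^+)$. We also allow the two \emph{trivial} splittings, in which one member is $\Sigma$ and the other is void. We use two standard facts.

\begin{enumerate}
\item[(P1)] For each splitting, the facets can be ordered $\tau_1,\dots,\tau_m$, with those of $\Sigma^-$ first, so that the following holds. Let $\Lambda_j^-$ and $\Lambda_j^+$ be generated by the $\tau_l$ with $l<j$ and with $l>j$, respectively. Each is void or shellable, hence CM, and $(\partial\tau_j\cap\Lambda_j^-,\ \partial\tau_j\cap\Lambda_j^+)$ is a splitting of $\partial\tau_j$. This is the Bruggesser--Mani line shelling together with its reverse \cite[\S8.2]{Zi}.
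\item[(P2)] For a nontrivial splitting, $\Sigma^-\cap\Sigma^+$ is isomorphic to the boundary complex of an $(n-1)$-polytope. That polytope is the vertex figure of the chosen point in its convex hull with $P$ \cite[Theorem 5.2.1]{Gr}.
\end{enumerate}

\begin{proposition}\label{prop:poly}
For any field $k$, the boundary of every polytope is good over $k(a)$.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $n$, for every splitting and every word $v$ of length $n$:
\begin{equation}\label{eq:T}
x\in X_v(\Sigma),\quad x|_{\Sigma^-}=0,\quad(\varphi_vx)|_{\Sigma^+}=0\qquad\Longrightarrow\qquad x=0.
\end{equation}
For void $\Sigma^-$, this says that $\varphi_v$ is injective, so goodness follows from Corollary \ref{cor:inj}. The statement is clear if $n=0$ or if $\Sigma^+$ is void, so we exclude these cases. By induction, all CM subcomplexes of $\Sigma$ are admissible.

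\emph{Case $v=w\cc$.} Order the facets as in (P1), and let $\tau_r,\dots,\tau_m$ be those of $\Sigma^+$. We index components by $j$ in place of $\tau_j$. Put
\[
U_0=\{u\in U_w(\Sigma):u_j=0\text{ for }j<r\}\subseteq W_w(\Sigma^+).
\]
By \eqref{eq:top}, it suffices to prove injectivity of
\begin{equation}\label{eq:rel}
U_0\longrightarrow W_w(\Sigma^+)/U'_w(\Sigma^+),\qquad u\longmapsto au.
\end{equation}
For $j\ge r$, define two subspaces of $V_w(\tau_j)$:
\begin{align*}
F_j&=\{u_j: u\in U_w(\Sigma),\ u_l=0\text{ for }l<j\},\\
G_j&=\{u'_j: u'\in U'_w(\Sigma^+),\ u'_l=0\text{ for }l>j\}.
\end{align*}

We claim that $F_j\cap G_j=0$. Let $u=\theta_nx$ be as in the definition of $F_j$. Then $\theta_n(x|_{\Lambda_j^-})=0$, so $x|_{\Lambda_j^-}=0$ by Lemma \ref{lem:free}. Hence $u_j=x|_{\partial\tau_j}$ restricts to zero on $\partial\tau_j\cap\Lambda_j^-$. Let $u'=\varphi_w^{-1}\theta_ny$ be as in the definition of $G_j$. The same argument gives $y|_{\Lambda_j^+}=0$. Hence $\varphi_wu'_j=y|_{\partial\tau_j}$ restricts to zero on $\partial\tau_j\cap\Lambda_j^+$. The claim now follows from \eqref{eq:T} for $\partial\tau_j$. Looking at the last nonzero component of a vector, we conclude that
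\begin{equation}\label{eq:trans}
\Big(\bigoplus_{j\ge r}F_j\Big)\cap U'_w(\Sigma^+)=0.
\end{equation}

All these spaces are defined over $k(a_\rho:\rk\rho<n)$, and the matrix of \eqref{eq:rel} is linear in the $a_{\tau_j}$. So it suffices to prove injectivity after substituting $a_{\tau_j}=t^j$, where $t$ is a new indeterminate. Over that subfield, lift a basis of each $F_j$ to vectors $u\in U_0$ with $u_l=0$ for $l<j$. Together these lifts form a basis of $U_0$. For such a vector, $t^{-j}au$ is a polynomial in $t$ whose value at $t=0$ is $u_j\in F_j$. By \eqref{eq:trans}, these values are independent modulo $U'_w(\Sigma^+)$. Thus \eqref{eq:rel} is injective.

\emph{Case $v=w\ee$.} Here $\varphi_v$ is the identity, so we may assume that the splitting is nontrivial. The sphere $H=\Sigma^-\cap\Sigma^+$ is good, by (P2) and induction. Put $\Gamma=\Sigma^{(n-1)}$ and $\Gamma^\pm=(\Sigma^\pm)^{(n-1)}$. There is an exact sequence
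\[
0\to R(\Gamma)\to R(\Gamma^-)\oplus R(\Gamma^+)\to R(H)\to0,
\]
in which all four complexes are admissible of rank $n-1$.

Each of the first $n-1$ steps of the construction takes a graded piece or the cokernel of a map. By Lemma \ref{lem:free}, these maps are injective on all terms. So the sequence stays exact with $X_w$ or $Y_w$ in place of $R$. Since $\varphi_w(H)$ is injective, the snake lemma shows that
\[
\coker\varphi_w(\Gamma)\longrightarrow\coker\varphi_w(\Gamma^-)\oplus\coker\varphi_w(\Gamma^+)
\]
is injective. This is the restriction map $X_v(\Sigma)\to X_v(\Sigma^-)\oplus X_v(\Sigma^+)$, so \eqref{eq:T} holds.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec:proofs}

We first pass from indeterminates to general scalars in $k$. Perform the construction over the polynomial ring $k[a]$. For a complex of rank $|v|$, the modules $X_v$ and $Y_v$ are finitely generated over $k[a]$. They become free after inverting one nonzero polynomial, and $\varphi_v$ is then given by a matrix. The construction commutes with specialization. So if $\varphi_v$ is injective or bijective over $k(a)$, the same holds for general $a_\sigma\in k$. We apply this to finitely many complexes and words, with $\omega=\sum_\sigma a_\sigma x_\sigma$.

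\begin{proof}[Proof of Theorem \ref{B}]
By Propositions \ref{prop:an} and \ref{prop:poly}, all cell boundaries are good over $k(a)$. Hence $\Gamma$ is admissible over $k$ for general $\omega$. Apply Proposition \ref{prop:fil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Consider $k[y_1,\dots,y_m]/(y_1^2,\dots,y_m^2)$, in characteristic $0$ or greater than $m$. For $r\le m/2$, multiplication by $(\sum y_l)^{m-2r}$ is a bijection from degree $r$ to degree $m-r$. Indeed, its matrix is $(m-2r)!$ times the inclusion matrix of $r$-subsets in $(m-r)$-subsets. By Wilson's theorem \cite{Wi}, the latter has an integral diagonal form with entries $\binom{m-r-s}{r-s}$, $0\le s\le r$, and these are nonzero in $k$.

Take $m=|J\setminus I|$. Under the same condition on the characteristic, it follows that
\[
\omega^{j-i}\colon k[I,J]_i\to k[I,J]_j\quad\text{is}\quad
\begin{cases}\text{injective}&\text{if }i+j\le|I|+|J|,\\ \text{surjective}&\text{if }i+j\ge|I|+|J|.\end{cases}
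\]
Injectivity and surjectivity in fixed degrees are both preserved by extensions of graded modules.

For (1), use the filtration of Theorem \ref{B}. The only interval module with $m=d$ is $k[\emptyset,[d]]$. If it occurs, refine it into $k[\{d\},[d]]$ and $k[\emptyset,[d-1]]$, which have weights $d+1$ and $d-1$. Now every quotient has $m\le d-1$ and weight between $d-1$ and $d+1$. This proves (1).

For (2), Corollary \ref{cor:cycle} and Proposition \ref{prop:fil} give a filtration with weights $d$ and $d+1$ only. For (3), $\Gamma$ itself is good by Proposition \ref{prop:an} or \ref{prop:poly}, so only weight $d$ occurs.
\end{proof}

We now recall Karu's notion \cite[Definition 1.1]{Ka}, in our notation. Let $M$ be a free multigraded $\mathbb C[\theta_i,\dots,\theta_n]$-module with a Poincar\'e pairing. Write $M/\theta_iM=M^0\oplus M^1$ according to the degree in color $i$. A \emph{Lefschetz operation} begins with a self-adjoint operator $L_i$ of degree $\varepsilon_i$ such that $L_i\colon M^0\to M^1$ is injective and its cokernel $Q$ is killed by $\theta_{i+1}$. For $i=n$ the cokernel should be zero. The same is then required recursively of $Q$, suitably shifted, and of $C\otimes\mathbb C[\theta_{i+1}]$. Here $C$ is the image of
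\[
L_i\colon M^0/\theta_{i+1}M^0\longrightarrow M^1/\theta_{i+1}M^1.
\]
Karu proved that suitable operators exist for complete fans. He conjectured that they can be taken to be multiplications by general ring elements.

\begin{corollary}[{\cite[Conjecture 1.3]{Ka}}]\label{cor:karu}
Let $\Sigma$ be any regular CW sphere of rank $n$, for example the one cut out on the unit sphere by a complete fan in $\mathbb R^n$. Multiplication by general elements $\omega_i$ of degree $\varepsilon_i$, $1\le i\le n$, defines a Lefschetz operation on $\mathbb C[\sd\Sigma]$.
\end{corollary}

\begin{proof}
Multiplications are self-adjoint for the Poincar\'e pairing. They commute with all the maps used to define Karu's induced pairings, so they are self-adjoint for those as well.

Each map $M^0\to M^1$ in the recursion is $\varphi_w(\Sigma)$ for a word $w$ ending in $\cc$. The first is $\varphi_\cc$. If the current map is $\varphi_w$, then $Q=X_{w\ee}$, and \eqref{eq:two} gives $C=X_{w\cc}\oplus Y_{w\cc}$. So the next maps are $\varphi_{w\ee\cc}$, if a color remains, and $\varphi_{w\cc}$. By Proposition \ref{prop:an}, $\Sigma$ is admissible and good for general $\omega$. The required properties follow from Lemma \ref{lem:free} when $|w|<n$, and from goodness when $|w|=n$.
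\end{proof}

\section{Proof of Theorem \ref{C}}

Let $\Delta_0$ be the $(d-1)$-skeleton of a simplex with $N$ vertices, where $N$ is large. Form $\Delta$ by adding one facet, consisting of $d-1$ old vertices and one new vertex. Both complexes are shellable.

Let $E(n,j)$ be the number of permutations of $[n]$ with $j$ descents, and put $E_n(t)=\sum_jE(n,j)t^j$. This is the $h$-polynomial of the barycentric subdivision of an $(n-1)$-simplex. Its coefficients are symmetric about $(n-1)/2$ and increase strictly up to the middle.

Fix a field, an l.s.o.p.\ $\Theta$ of $k[\sd\Delta]$, a linear form $\omega$, and an integer $i$ with $1\le i<d/2$. Put $A=k[\sd\Delta]/(\Theta)$.

\emph{The map is not injective.} Let $Z$ be the kernel of the surjection $A\to k[\sd\Delta_0]/(\Theta)$. Both face rings are CM of dimension $d$, so the Hilbert series of $Z$ is the difference of their $h$-polynomials. By inclusion--exclusion, this difference is $E_d(t)-(1-t)E_{d-1}(t)$. Put $\eta_j=E(d-1,j)$. The recurrence $E(d,j)=(j+1)\eta_j+(d-j)\eta_{j-1}$ gives
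\[
\dim Z_j=j\eta_j+(d-j+1)\eta_{j-1}.
\]
Using $\eta_j=\eta_{d-2-j}$ and $\eta_{i-2}<\eta_{i-1}\le\eta_i$, we obtain
\[
\dim Z_i-\dim Z_{d-i}=i(\eta_i-\eta_{i-2})+(d-2i)(\eta_{i-1}-\eta_{i-2})>0.
\]
Since $Z$ is an ideal, $\omega^{d-2i}$ maps $Z_i$ to $Z_{d-i}$. It therefore has a nonzero kernel.

\emph{The map is not surjective.} The chains that end in a given facet of $\Delta$ contribute $tE_d(t)$ to the $h$-polynomial of $\sd\Delta$. There are $O(N^{d-1})$ other chains. Hence
\[
\dim A_{d-i}-\dim A_i=\binom Nd\big(E(d,i)-E(d,i-1)\big)+O(N^{d-1}).
\]
This is positive for all $1\le i<d/2$ once $N$ is large enough, depending only on $d$. \qed

\medskip
For $d=3$ one can take $N=5$. Then $\Delta$ has $6$ vertices and $11$ triangles, and $h(\sd\Delta)=(1,26,35,4)$. Since $\dim Z_1=4$ and $\dim Z_2=2$, every map $\omega\colon A_1\to A_2$ has rank at most $24$.

\end{document}
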